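\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
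\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sn}{\mathsf n}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[W$^*$-Superrigidity for Hyperbolic Lattices]{W$^*$-Superrigidity for \\ Real and Complex Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mostow rigidity for the von Neumann algebras of hyperbolic lattices. Let $\G$ be any lattice in the isometry group of real hyperbolic space of dimension at least $4$, or of complex hyperbolic space of dimension at least $2$. Then every group $\La$ with $L(\La)\cong L(\G)$ is isomorphic to $\G$, and every isomorphism between the two factors comes from a group isomorphism, a character and an inner automorphism. In particular, a finite volume hyperbolic manifold of dimension at least $4$ is determined up to isometry by the II$_1$ factor of its fundamental group. Together with recent work of OpenAI on lattices with property (T), this gives W$^*$-superrigidity for the lattices of all connected non-compact simple Lie groups with trivial center other than $PSL_2(\R)$, where it fails, and $PSL_2(\C)$.
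\end{abstract}

\maketitle

\section{Introduction}

\noindent The von Neumann algebra $L(\G)$ of a countable group $\G$, introduced by Murray and von Neumann \cite{MvN43}, is generated by the unitaries $\{u_\gamma\}_{\gamma\in\G}$ of the left regular representation. It is a II$_1$ factor when $\G$ is icc, and a basic problem is to decide how much of $\G$ can be read from this factor. The strongest possible answer is that $\G$ is {\it W$^*$-superrigid}: up to isomorphism, no other group has the same von Neumann algebra.

Often very little survives. All icc amenable groups give the same factor \cite{Co76}. So do all non-abelian free groups, by a recent theorem of OpenAI \cite{OA26c}, and Shlyakhtenko \cite{Shl26} showed that the fundamental groups of closed orientable hyperbolic surfaces give free group factors as well.

In the other direction, Popa's deformation/rigidity theory has produced W$^*$-superrigid groups among generalized wreath products \cite{IPV13,BV14}, amalgamated free products \cite{CI18} and wreath-like products \cite{CIOS23}. Connes' conjecture that all icc groups with property (T) are W$^*$-superrigid was disproved independently by OpenAI and by Zhou (see \cite{Zh26}), but it holds for lattices over local fields of characteristic zero \cite{OA26a,OA26b}. Each of these superrigidity theorems draws on property (T) or on commuting non-amenable subgroups. In the amalgams of Chifan and Ioana \cite{CI18}, for example, the vertex groups are direct products.

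Among simple Lie groups, this leaves the two families $SO(n,1)$ and $SU(n,1)$. Their lattices have neither source of rigidity. The associated factors have Haagerup's property and the complete metric approximation property \cite{CH89}, and they are strongly solid \cite{Si11}. In all these respects they resemble the factors of free groups and surface groups, which are lattices in $SO(2,1)$. On the other hand, Mostow's theorem \cite{Mo73,Pr73} separates dimension two sharply from the higher dimensions. Our main result shows that von Neumann algebras see this difference.

\begin{main}\label{A}
Let $X$ be the real hyperbolic space $\mathbb H^n_\R$ with $n\geqslant 4$, or the complex hyperbolic space $\mathbb H^n_\C$ with $n\geqslant 2$. Let $\G<\Isom(X)$ be any lattice.

Suppose that $\Theta:L(\G)\to L(\La)$ is a $*$-isomorphism, where $\La$ is an arbitrary countable group with canonical unitaries $\{v_\lambda\}_{\lambda\in\La}$. Then $\Theta$ has the form
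$$\Theta(u_\gamma)=\chi(\gamma)\,w\,v_{\iota(\gamma)}\,w^*,\qquad\gamma\in\G,$$
for a group isomorphism $\iota:\G\to\La$, a character $\chi:\G\to\mathbb T$ and a unitary $w\in L(\La)$.
\end{main}

The lattice need not be cocompact, torsion free or arithmetic.

\begin{examples}
The following groups are W$^*$-superrigid by Theorem \ref{A}.
\begin{enumerate}
\item[(a)] The groups $PO(n,1;\mathbb Z)$ for $n\geqslant4$, and the Picard groups $PU(n,1;\mathbb Z[i])$ for $n\geqslant2$.
\item[(b)] The Coxeter group generated by the reflections in the facets of the right-angled $120$-cell in $\mathbb H^4_\R$.
\item[(c)] The fundamental group of any closed hyperbolic manifold of dimension at least $4$. If the manifold contains a connected separating totally geodesic hypersurface, this group is an amalgamated free product. Unlike the amalgams of \cite{CI18}, it is word hyperbolic.
\end{enumerate}
\end{examples}

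\begin{Remark}
Theorem \ref{A} is false for $\mathbb H^2_\R$ by \cite{OA26c,Shl26}. We do not know whether it holds for $\mathbb H^3_\R$. The proof of Theorem \ref{length} below needs the volume growth exponent of $X$ to exceed $2$, and for $\mathbb H^3_\R$ it equals $2$.
\end{Remark}

In geometric terms, the factor remembers the manifold and has only the obvious symmetries.

\begin{mcor}\label{B}
Let $Y,Y'$ be complete connected finite volume manifolds, each locally isometric to one of the spaces in Theorem \ref{A}. Then $L(\pi_1Y)\cong L(\pi_1Y')$ if and only if $Y$ and $Y'$ are isometric. Moreover, $\Out(L(\pi_1Y))\cong H^1(Y,\mathbb T)\rtimes\Isom(Y)$.
\end{mcor}

Adding the property (T) case from \cite{OA26a,OA26b} gives the following statement. This is the only place where we use results of those papers.

\begin{mcor}\label{C}
Let $G$ be a connected non-compact simple Lie group with trivial center, not isomorphic to $PSL_2(\R)$ or $PSL_2(\C)$, and let $\G<G$ be a lattice. Every countable group $\La$ with $L(\La)\cong L(\G)$, or with $C^*_r(\La)\cong C^*_r(\G)$, is isomorphic to $\G$.
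\end{mcor}

\subsection*{Comments on the proof of Theorem \ref{A}}
Let $M=L(\G)=L(\La)$. As in \cite{IPV13,CI18}, we study the comultiplication $\triangle(v_\lambda)=v_\lambda\otimes v_\lambda$ of \cite{PV10}. It makes $M\ot\B(\ell^2\G)$ a von Neumann coupling of $\G$ with itself, in the sense of \cite{IPR24}. We show that this coupling contains a commutative one. This follows the self-coupling strategy of Furman \cite{Fu99}, which Bader, Furman and Sauer \cite{BFS13} carried out for measure couplings of real hyperbolic lattices under an integrability hypothesis. An isomorphism of factors comes with no integrability, and this is the main difficulty.

In Section \ref{3} we prove that, on average over $\delta\in\G$, a definite part of the Fourier expansion of $\triangle(u_\delta)$ is carried by elements which have the same length as $\delta$, up to a bounded error. Otherwise, the bimodule of the Gaussian deformation \cite{PS12,Si11} would have matrix coefficients decaying faster than $e^{-r}$ at distance $r$. Such decay forces the first cohomology to vanish, a principle due to Shalom \cite{Sh00a}. We then argue in the spirit of Popa's spectral gap rigidity \cite{Po08}, with cocycles in place of invariant vectors. Rescaling the deformation as in \cite{Sh00b} yields a non-zero harmonic cocycle in a Hilbert space ultrapower. It could concentrate on projections of small trace, where the deformation cannot be linearized. We exclude this by taking absolute values and using the bi-exactness of both $\G$ and $\La$.

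In Section \ref{4} we use this length estimate to build an operator valued boundary map on the light cone of $X$. In Section \ref{5} we prove that its values commute. The boundary map is shown to commute with the Knapp--Stein operators and to preserve the Lorentzian pairing, and a Lie algebra identity then forces it to commute with the flip of two cones. Operator valued boundary maps with a radial variable, packing estimates, and the goal of proving commutation all appear in \cite{OA26a}. The commutation argument given there in rank one is different and rests on locality.

Finally, in Section \ref{6}, a theorem of Popa and Vaes \cite{PV14} shows that the commutative coupling has atoms, and the height criterion of \cite{IPV13} concludes the proof.

\section{Preliminaries}

\subsection{Terminology and quoted results}
We fix a free ultrafilter $\omega$ on $\mathbb N$. We write $\cH_\omega$ for the ultrapower of a Hilbert space and $Q^\omega$ for that of a tracial von Neumann algebra $(Q,\tau)$. Thus $L^2(Q)\subseteq L^2(Q^\omega)\subseteq L^2(Q)_\omega$. A unitary representation is {\it tempered} if it is weakly contained in the regular representation. The ultrapower of a representation of a countable group is weakly contained in that representation. The letter $C$ denotes constants which may change from line to line, and $f\asymp f'$ means $C^{-1}f\leqslant f'\leqslant Cf$. We use Popa's intertwining relations $\prec$ and $\prec^s$ as in \cite[Section 2.2]{CI18}.

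A group $\La$ is {\it bi-exact} if it is exact and there are unit vectors $\zeta_x\in\ell^2\La$, $x\in\La$, with $\|\zeta_{sxt}-s\cdot\zeta_x\|\to0$ as $x\to\infty$, for all $s,t\in\La$. The lattices in Theorem \ref{A} are finitely generated, icc, non-amenable, weakly amenable and bi-exact (see \cite{CH89,Sk88,PV14}).

\begin{theorem}[\cite{DP23}]\label{DP}
If $\G$ is bi-exact and $L(\La)\cong L(\G)$, then $\La$ is bi-exact.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{IPV13}}]\label{IPV}
Let $L(\G)=L(\La)$ be a II$_1$ factor. If $\inf_\gamma\max_\lambda|\tau(u_\gamma v_\lambda^*)|>0$, then $\mathbb T\G=w\mathbb T\La w^*$ for some unitary $w$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{PV14}}]\label{PV}
Let $\G$ be weakly amenable and bi-exact, $Q$ tracial, and $B\subseteq Q\ot L(\G)$ an abelian von Neumann subalgebra. Then $B\prec Q\otimes1$, or the algebra generated by the normalizer of $B$ is amenable relative to $Q\otimes1$.
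\end{theorem}

The next lemma expresses the local reflexivity of exact C$^*$-algebras. We use it as in \cite{Oz04}.

\begin{lem}[{\cite[Sections 9.2 and 9.3]{BO08}}]\label{LR}
Let $\La$ be an exact group and $\mathcal B$ a unital C$^*$-algebra. A $*$-representation of $L(\La)\otimes_{\rm alg}\mathcal B$ which is normal on $L(\La)$ and min-continuous on $C^*_r(\La)\otimes_{\rm alg}\mathcal B$ is min-continuous.
\end{lem}

Applying this twice shows that a normal $L(\La)$-bimodule which is tempered as a representation of $\La\times\La$ is weakly contained in the coarse bimodule. If $L(\La)=L(\G)$, the conjugation representation of $\G$ on such a bimodule is therefore tempered.

\subsection{Hyperbolic spaces}
From now on $X$ and $\G$ are as in Theorem \ref{A}, and $G=\Isom(X)$. The identity component $G^\circ$ has index $2$. Put $d=n-1$ in the real case and $d=2n$ in the complex case. Thus $d\geqslant3$.

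Let $\mathbb K$ be $\R$ or $\C$ accordingly. The non-zero vectors $x\in\mathbb K^{n+1}$ with $|x_0|^2\geqslant\sum_{i\geqslant1}|x_i|^2$, taken modulo scalars of modulus one, form the solid cone $\overline\cC=\{t(1,z)\mid t>0,\ |z|\leqslant1\}$. We call $z$ the {\it direction} of $t(1,z)$. The group $G$ acts on $\overline\cC$, commutes with dilations, and preserves
$$[x,y]=\Big|x_0\bar y_0-\sum_{i\geqslant1}x_i\bar y_i\Big|.$$
We have $X=\{x\mid[x,x]=1\}$, with $\cosh\dist(x,y)=[x,y]$. The {\it light cone} is $\cC=\{x\mid[x,x]=0\}=\R_+\times S$, where $S$ is the unit sphere of $\mathbb K^n$. It carries the $G$-invariant measure $t^{d-1}dt\,dz$, where $dz$ is the uniform probability measure.

Let $o=(1,0)$, let $K$ be its stabilizer, and put $|g|=\dist(o,go)$. Let $b_\pm=2^{-1/2}(1,\pm e_1)$, and let $A=\{a_r\}$ be the group of transvections with $a_rb_\pm=e^{\pm r}b_\pm$. The joint stabilizer $K_0<K$ of $b_+$ and $b_-$ meets both components of $G$. The stabilizer of $b_\pm$ is $K_0N^\pm$, where $N^\pm$ are the horospherical subgroups. By Moore's theorem \cite{HM79}, a vector in a unitary representation of $G$ which is fixed by a non-compact closed subgroup is fixed by $G^\circ$. Hence $K_0A$-fixed vectors are $G$-fixed, and $\G$ acts ergodically on $S\times S$. The action of $\G$ on $S$ is topologically amenable.

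We normalize Haar measure so that $\G$ has covolume one. In the coordinates $g=ka_rk'$ it equals $\Upsilon(r)\,dr\,dk\,dk'$, where $\Upsilon(r)$ is a multiple of $\sinh^{n-1}r$ in the real case and of $\sinh^{2n-1}r\cosh r$ in the complex case. So $\Upsilon(r)\asymp e^{dr}$ for $r\geqslant1$. Let $\beta_r$ be the normalized Haar measure of $\{|g|\leqslant r\}$. For $0<s<d/2$, the spherical function $\phi_s(g)=\int_S[go,(1,z)]^{-s}dz$ satisfies $\phi_s(g)\asymp e^{-s|g|}$. The compactly supported $K$-bi-invariant measures form a commutative convolution algebra, and integration of $\phi_s$ is multiplicative on it.

\subsection{Decay of coefficients and cohomology}
For a unitary representation $\Pi$ of $G$, put
$$I_r(v,w)=\int|\ip{\Pi(g)v}{w}|\,d\beta_r(g),\qquad r\geqslant1.$$
Fix a sequence $r_j\to\infty$, to be specified in Section \ref{3}. We call $\Pi$ {\it fast} if there is $C$ such that
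$$\sup_{r\geqslant1}e^rI_r(v,w)\leqslant C\|v\|\|w\|\quad\text{and}\quad\lim_je^{r_j}I_{r_j}(v,w)=0,\qquad\text{for all }v,w.$$
Given the first condition, it suffices to check the second on a total set. A representation of $\G$ is {\it fast} if the induced representation of $G$ is fast. The property passes to subrepresentations and finite direct sums, and it excludes non-zero invariant vectors.

The following lemma uses the power trick of \cite{CHH88}.

\begin{lem}\label{power}
Let $0<s<d/2$, and assume that $I_r(v,w)=O(e^{-sr})$ for all $v,w$ in a total subset of $\Pi$. Then $I_r(v,w)\leqslant Ce^{-sr}\|v\|\|w\|$ for all vectors of every representation weakly contained in $\Pi$.

In particular, tempered representations of $G$ and of $\G$ are fast.
\end{lem}

{\it Proof.} It suffices to prove that $\|\Pi(\nu)\|\leqslant\int\phi_s\,d\beta_r$ for every complex measure $\nu$ with $|\nu|\leqslant\beta_r$. Let $f,f'$ be the densities of $\beta_r^{*2m}$ and $\beta_r^{*(2m-1)}*\beta_{r+1}$, viewed as radial functions on $X$. Then $f(x)\leqslant Cf'(y)$ whenever $\dist(x,y)\leqslant1$. So $\sup f\leqslant C\inf f'$ on each shell $\{j\leqslant|g|<j+1\}$. If $v$ is in the span of the total set, the integral of $|\ip{\Pi(g)v}v|$ over a shell is at most a constant $C_v$ times that of $\phi_s$. Hence
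$$\ip{\Pi(\nu^**\nu)^mv}{v}\leqslant CC_v\int\phi_sf'=CC_v\Big(\int\phi_s\,d\beta_r\Big)^{2m-1}\int\phi_s\,d\beta_{r+1}.$$
Letting $m\to\infty$ bounds the support of the spectral measure of $\Pi(\nu^**\nu)$ at $v$. These vectors are dense, so the norm bound follows. For the last assertion, take $s=5/4$ and the regular representation, and recall that induction preserves weak containment. \hfill$\blacksquare$

\begin{lem}\label{harmonic}
Let $G$ act on a Hilbert space $\cH$ by affine isometries, with linear part $\Pi$. Let $F:X\to\cH$ be a non-constant equivariant harmonic map, and let $v_i$ be the images under $dF_o$ of an orthonormal basis. Then $\|F(go)-F(o)\|\to\infty$ as $g\to\infty$, and
$$\max_{i,j}|{\rm Re}\ip{\Pi(g)v_i}{v_j}|\asymp e^{-|g|},\qquad\text{for }|g|\geqslant1.$$
\end{lem}

{\it Proof.} We have $\|F(x)-F(y)\|^2=\psi(\dist(x,y))$ for some function $\psi$. The Laplacian of this expression in $x$ is the constant $2E$, where $E=\sum\|v_i\|^2>0$. Hence $\psi'(r)=2E\,\Upsilon(r)^{-1}\int_0^r\Upsilon$. Therefore $\psi'(r)\to2E/d$ and $\psi''(r)=O(e^{-2r})$.

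Now differentiate once in $x$ and once in $y$, using a parallel frame along the geodesic from $x$ to $y$ which diagonalizes the curvature. The form $2{\rm Re}\ip{dF_x(\cdot)}{dF_y(\cdot)}$ is diagonal in this frame. Its entries are $\psi''(r)$ along the geodesic, $\psi'(r)/\sinh r$ in the directions of curvature $-1$, and $2\psi'(r)/\sinh2r$ in the direction of curvature $-4$, if there is one. Directions of curvature $-1$ always exist. Since the vectors $\Pi(g)v_i$ are the images under $dF_{go}$ of an orthonormal basis, the lemma follows. \hfill$\blacksquare$

\begin{lem}\label{vanish}
If $\rho$ is a fast representation of $\G$, then $H^1(\G,\rho)=0$.
\end{lem}

{\it Proof.} We may assume that $\rho$ is separable. Put $\Pi=\Ind_\G^G\rho$. Shalom \cite[Section 3]{Sh00a} proved that our lattices are square integrable: for a suitable fundamental domain, the word length of the associated cocycle $G\times G/\G\to\G$ is in $L^2(G/\G)$, locally uniformly in the $G$-variable. (This is trivial for cocompact lattices.) So an affine action of $\G$ with linear part $\rho$ induces a continuous affine action of $G$, with linear part $\Pi$, on a space of $\G$-equivariant maps defined on $G$. A $G$-fixed map is constant, and its value is $\G$-fixed. It thus suffices to find a $G$-fixed point.

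For large $r$ we have $\|\Pi(\beta_r)\|<1$, so averaging with respect to $\beta_r$ has a unique fixed point $\zeta$. Every compactly supported $K$-bi-invariant probability measure commutes with $\beta_r$, and hence fixes $\zeta$. Therefore $F(go)=g\cdot\zeta$ is well defined and has the mean value property. It is smooth and harmonic. Since $\Pi$ is fast, Lemma \ref{harmonic} shows that $F$ is constant. \hfill$\blacksquare$

We also need the standard proper cocycle of $G$.

\begin{lem}\label{pi}
There are an orthogonal representation $\pi$ of $G$, on a real Hilbert space $\cK_\R$ with complexification $\cK$, and a cocycle $c_\pi:G\to\cK_\R$ with the following properties.
\begin{enumerate}
\item $\|c_\pi(g)\|\to\infty$ as $g\to\infty$.
\item $\ip{\pi(g)v}w=O(e^{-|g|})$, for $v,w$ in a total subset of $\cK$.
\item There is a unital $*$-homomorphism from $C(S)$ to the Calkin algebra of $\cK$ which intertwines the action of $G$ on $C(S)$ with $\Ad\pi$.
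\end{enumerate}
\end{lem}

{\it Proof.} In the real case, let $\cK$ be the Sobolev space $H^{d/2}(S)$ modulo constants, with $\|f\|^2=\sum_\ell\ell(\ell+1)\cdots(\ell+d-1)\|f_\ell\|_2^2$ in terms of spherical harmonics. In the complex case, let $\cK=\mathcal D\oplus\overline{\mathcal D}$, viewed as a space of pluriharmonic functions on the ball modulo constants. Here $\mathcal D$ consists of the holomorphic functions with $\|\sum f_\alpha z^\alpha\|^2=\sum|\alpha|\frac{\alpha!}{|\alpha|!}|f_\alpha|^2<\infty$. It is classical that composition with $g^{-1}$ defines an irreducible unitary representation $\pi$ of $G$ on $\cK$ \cite{JW77,Zh91}. Let $\cK_\R$ consist of the real functions.

The class $c_\pi(g)$ of $z\mapsto\log[go,(1,z)]$ is a non-zero cocycle which vanishes on $K$. Since $\pi$ has no $K$-fixed vector, $go\mapsto c_\pi(g)$ has the mean value property. Lemma \ref{harmonic} gives (1), and also (2) for the vectors $\pi(h)v_i$, $h\in G$.

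For (3), the constant functions may be ignored, since they span a space of dimension one. In the real case, the norm is defined by an elliptic pseudodifferential operator. So multiplication by $f\in C^\infty(S)$ is bounded, and its adjoint is multiplication by $\bar f$ modulo compact operators. The resulting equivariant $*$-homomorphism extends to $C(S)$.

In the complex case, multiplication by $z_i$ on $\mathcal D$ is a weighted shift with squared weights $(\alpha_i+1)/|\alpha|$. In the Calkin algebra these commuting shifts are normal and satisfy $\sum z_i^*z_i=1$, so they define a representation of $C(S)$. It is $G^\circ$-equivariant, because $z_i\circ g^{-1}$ is a quotient of affine functions whose denominator does not vanish on $S$. On $\overline{\mathcal D}$ we use multiplication by $\bar z_i$ in the same way. The sum is $G$-equivariant. \hfill$\blacksquare$

\subsection{Absolute values in ultrapowers}\label{abs}
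Let $Q\subseteq\tilde Q$ be tracial von Neumann algebras. For $\xi\in L^2(\tilde Q)$, put $\mathsf l_Q\xi=E_Q(\xi\xi^*)^{1/2}$ and $\mathsf r_Q\xi=E_Q(\xi^*\xi)^{1/2}$. These are positive vectors of $L^2(Q)$ with the same norm as $\xi$. We have
\begin{equation}\label{kato}
|\ip\xi\eta|^2\leqslant\ip{\mathsf l_Q\xi}{\mathsf l_Q\eta}\,\ip{\mathsf r_Q\xi}{\mathsf r_Q\eta}.
\end{equation}
For $Q=\tilde Q$, write $\xi=u|\xi|$ and $\eta=v|\eta|$, and apply the Cauchy--Schwarz inequality to $\tau\big((|\eta|^{1/2}v^*u|\xi|^{1/2})(|\xi|^{1/2}|\eta|^{1/2})\big)$. The general case then follows from the Wigner--Yanase--Lieb inequality $\tau(x^{1/2}y^{1/2})\leqslant\tau(E_Q(x)^{1/2}E_Q(y)^{1/2})$, for $x,y\in L^1(\tilde Q)_+$ (see \cite{Ko82}). As in \cite{AY81}, \eqref{kato} implies that $\mathsf l_Q$ and $\mathsf r_Q$ are $\sqrt2$-Lipschitz. So these maps, and \eqref{kato}, pass to Hilbert space ultrapowers.

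We say that a representation $\rho$ of $\G$ is {\it dominated} by $\rho_1$ and $\rho_2$ if there are continuous, equivariant, norm preserving maps $\mathsf l,\mathsf r$ from the space of $\rho$ to those of $\rho_1,\rho_2$ which satisfy \eqref{kato}, with both factors on the right non-negative. Applying $\mathsf l,\mathsf r$ pointwise and using the Cauchy--Schwarz inequality, we get the same relation between the induced representations, and then $I_r(v,w)^2\leqslant I_r(\mathsf lv,\mathsf lw)I_r(\mathsf rv,\mathsf rw)$. Hence {\it a representation dominated by fast representations is fast}.

Call a sequence of projections $p_k\in Q$ {\it small} if $\lim_\omega\tau(p_k)=0$. A vector $(\xi_k)\in L^2(\tilde Q)_\omega$ is {\it left regular over $Q$} if $\lim_\omega\|p_k\xi_k\|=0$ for every small sequence. The {\it left singular} vectors are those orthogonal to the left regular ones. Small sequences are stable under finite suprema, so the vectors $(p_k\xi_k)$ are dense among the left singular ones. Right regular and right singular vectors are defined similarly.

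The left and right decompositions commute, and they split $L^2(\tilde Q)_\omega$ into four subspaces invariant under both actions of $Q$. The doubly regular subspace is a normal $Q$-bimodule containing $L^2(\tilde Q^\omega)$. If $Q=\tilde Q$, the left regular and the right regular subspaces both equal $L^2(Q^\omega)$. Put
$$\cE(Q)=L^2(Q)_\omega\ominus L^2(Q).$$

\begin{lem}\label{ascent}
Let $\G$ act by conjugation through a homomorphism $\G\to\mathcal U(Q)$. Assume that $\cE(Q)$ is fast, and that the part of $\cE(\tilde Q)$ which is doubly regular over $Q$ is fast. Then $\cE(\tilde Q)$ is fast.
\end{lem}

{\it Proof.} If $\xi$ is doubly singular, then $\mathsf l_Q\xi$ and $\mathsf r_Q\xi$ are singular, and so belong to $\cE(Q)$. Thus the doubly singular part is dominated by $\cE(Q)$, and is fast.

Let $\xi$ be left regular and right singular. Then $|\xi|$ is doubly singular. The vector $|\xi^*|$ is doubly regular, since $\|p_k|\xi_k^*|\|=\|p_k\xi_k\|$. It also lies in $\cE(\tilde Q)$: if $\xi_k=\xi_kp_k$, then the support of $|\xi_k^*|$ has trace at most $\tau(p_k)$. By \eqref{kato} for $\tilde Q$, this part is dominated by two parts already known to be fast. The remaining part is treated symmetrically. \hfill$\blacksquare$

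\section{Comparison of Lengths via W$^*$-Equivalence}\label{3}

\noindent The following notation is in force through Section \ref{6}.

\begin{assumption}\label{setup}
$M=L(\G)=L(\La)$ for some countable group $\La$. We put $P=M\ot M$, define $\triangle:M\to P$ by $\triangle(v_\lambda)=v_\lambda\otimes v_\lambda$, and write $U_\delta=\triangle(u_\delta)$, for $\delta\in\G$.
\end{assumption}

The group $\La$ is icc, so $\triangle(M)'\cap P=\C1$. It is bi-exact by Theorem \ref{DP}. Expand $U_\delta=\sum_\gamma U_\delta(\gamma)\otimes u_\gamma$, and put
\begin{equation}\label{p}
p(\delta,\gamma)=\|U_\delta(\gamma)\|_2^2=\sum_{\lambda\in\La}|\tau(u_\delta v_\lambda^*)|^2\,|\tau(u_\gamma v_\lambda^*)|^2.
\end{equation}
All rows and columns of this matrix have sum one.

Let $\Omega\subseteq G$ be the preimage of a fundamental domain for $\G$ in $X$. It is right $K$-invariant and has measure one. For almost every $h\in G$, define $\lfloor h\rfloor\in\G$ by $h\in\lfloor h\rfloor\Omega$. The probability measure
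$$\mu_r(\gamma)=\int_\Omega p(\lfloor hg\rfloor,\gamma)\,dh$$
on $\G$ depends only on $r=|g|$. This section is devoted to the following estimate.

\begin{theorem}\label{length}
There is $T>0$ such that
$$\liminf_{R\to\infty}\frac1R\int_0^R\mu_r\big(\{\gamma\in\G\mid r-T\leqslant|\gamma|\leqslant r+T\}\big)\,dr>0.$$
\end{theorem}

{\it Proof.} Put $\bar\mu_r=\int\mu_{|g|}\,d\beta_r(g)$ and $m_s(r)=\sum_\gamma\bar\mu_r(\gamma)e^{-2s|\gamma|}$. Since $\int_G\mu_{|g|}(\gamma)\,dg=\sum_\delta p(\delta,\gamma)=1$, we have $\bar\mu_r(\gamma)\leqslant Ce^{-dr}$. There are at most $Ce^{dj}$ elements with $|\gamma|\leqslant j$. Hence, for $0<s<d/2$ and $T\geqslant0$,
\begin{equation}\label{tail}
\sum_{||\gamma|-r|\geqslant T}\bar\mu_r(\gamma)e^{-2s|\gamma|}\leqslant C\big(e^{-(d-2s)T}+e^{-2sT}\big)e^{-2sr}.
\end{equation}
In particular, $m_s(r)=O(e^{-2sr})$. As $d\geqslant3$, this applies to $s=1$ and to $s=5/4$.

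It suffices to prove that $\liminf_re^{2r}m_1(r)>0$. Indeed, \eqref{tail} then gives $T_1$ such that $\bar\mu_r(\{||\gamma|-r|<T_1\})$ is bounded below for large $r$. The law of $r-|g|$ under $\beta_r$ has density at most $Ce^{-du}$ at $u\geqslant0$. So for some $T_2$, the integrals $\int_{r-T_2}^r\mu_u(\{||\gamma|-u|\leqslant T_1+T_2\})\,du$ are bounded below for large $r$, and the theorem follows.

Suppose instead that
\begin{equation}\label{contra}
e^{2r_j}m_1(r_j)\to0\qquad\text{for some sequence }r_j\to\infty.
\end{equation}
We use this sequence in the definition of fast representations. Unless stated otherwise, $\G$ acts by $\Ad U_\delta$.

\begin{claim}\label{EP}
$\cE(P)$ is fast.
\end{claim}

{\it Proof of Claim \ref{EP}.} We apply Lemma \ref{ascent} to $\triangle(M)\subseteq P$. The space $\cE(M)$ consists of the weakly null sequences in $\ell^2\G$. Since $\G$ is bi-exact, the isometry $u_x\mapsto u_x\otimes\zeta_x$ embeds it equivariantly in the ultrapower of the tensor product of the conjugation and regular representations. So $\cE(\triangle(M))\cong\cE(M)$ is tempered.

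Next, identify $L^2(P)$ with $\ell^2(\La\times\La)$. The bimodule structure over $\triangle(M)$ gives the action $(s,t)\cdot(x,y)=(sxt^{-1},syt^{-1})$ of $\La\times\La$. The space $\cE(P)$ is the sum of two invariant subspaces: the one on which $x$ tends to infinity, and $\ell^2\La\otimes\cE(M)$, on which $y$ does. Use the bi-exactness of $\La$, and tensor the basis vector at $(x,y)$ with $\zeta_x\otimes\zeta_{x^{-1}}$, respectively with $\zeta_y\otimes\zeta_{y^{-1}}$. As above, both subspaces are tempered for $\La\times\La$. By Lemma \ref{LR}, the part of $\cE(P)$ which is doubly regular over $\triangle(M)$ is tempered for $\G$. Lemmas \ref{power} and \ref{ascent} give the claim. \hfill$\square$

Let $\mathcal G$ be the Gaussian algebra of the representation $\pi$ from Lemma \ref{pi}. It is the abelian algebra generated by centered Gaussian variables $W(v)$, linear in $v\in\cK_\R$, of variance $\|v\|^2$. Put $\tilde P=M\ot(\mathcal G\rtimes\G)\supseteq P$. As a $P$-bimodule,
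$$L^2(\tilde P)=L^2(P)\oplus\big(\cK\otimes L^2(P)\big)\oplus\big(\cK'\otimes L^2(P)\big),$$
where $\cK'$ is the sum of the symmetric powers of $\cK$ of degree at least $2$. The right action is the one on $L^2(P)$. On the left, $y\otimes u_\gamma$ multiplies $L^2(P)$ and acts on $\cK$ and $\cK'$ through $\gamma$.

\begin{claim}\label{EPt}
$L^2(\tilde P)_\omega\ominus L^2(P)$ is fast.
\end{claim}

{\it Proof of Claim \ref{EPt}.} For $v,w\in L^2(\mathcal G)$ and $x,y\in P^\omega$, we have
\begin{equation}\label{coef}
|\ip{U_\delta(v\otimes x)U_\delta^*}{w\otimes y}|\leqslant\|x\|\|y\|\Big(\sum_\gamma p(\delta,\gamma)\,|\ip{\gamma\cdot v}w|^2\Big)^{1/2}.
\end{equation}
Indeed, the inner product equals $\tau(y^*U'xU_\delta^*)$, where $U'=\sum_\gamma\ip{\gamma\cdot v}wU_\delta(\gamma)\otimes u_\gamma$. Suppose that $\ip{\gamma\cdot v}w=O(e^{-s|\gamma|})$. Consider the vectors of the induced representation which are given on $\Omega$ by bounded functions times $v\otimes x$ and $w\otimes y$. For them, \eqref{coef} gives $I_r\leqslant Cm_s(r)^{1/2}$.

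On a total subset of $\cK'$ the coefficients are $O(e^{-2|\gamma|})$, so we may take $s=5/4$. By Lemma \ref{power}, $(\cK'\otimes L^2(P))_\omega$ is fast. On a total subset of $\cK$ we may take $s=1$. By Lemma \ref{power} and \eqref{contra}, $\cK\otimes L^2(P^\omega)$ is fast.

Write $(\cK\otimes L^2(P))_\omega=(\cK\otimes L^2(P)_\omega)\oplus\cW$, where $\cW$ is the common kernel of the compact operators on $\cK$. This decomposition commutes with right multiplication by bounded sequences in $P$. The right regular part of the first summand is $\cK\otimes L^2(P^\omega)$, which is also left regular. So the part which is doubly regular over $P$ equals $(\cK\otimes L^2(P^\omega))\oplus\cW_0$, for a normal $P$-bimodule $\cW_0\subseteq\cW$. We show that $\cW_0$ is tempered.

On $\cW$ we have commuting representations of $\B(L^2(P))$ and of the Calkin algebra of $\cK$. By Lemma \ref{pi}(3), $\pi|_\G$ extends on $\cW$ to the crossed product $C(S)\rtimes\G$, which is nuclear and contains $C^*_r(\G)$. We thus get a representation of $C^*_r(\G)\otimes_{\min}\B(L^2(P))$. Let $\mathcal B=C^*(M,M')$ act on the first leg of $L^2(P)$. By Fell's absorption principle, the action of $\mathcal B$ and the left and right actions of $1\otimes\C\G$ on $\cW$ extend to $\mathcal B\otimes_{\min}C^*_r(\G)\otimes_{\min}C^*_r(\G)^{\rm op}$.

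On $\cW_0$, two applications of Lemma \ref{LR} give continuity on $\mathcal B\otimes_{\min}M\otimes_{\min}M^{\rm op}$. By Fell's principle again, the representation of $\La\times\La$ on $\cW_0$ defined by $\triangle$ is tempered. Hence so is the representation of $\G$, by Lemma \ref{LR}.

We have shown that the part of $L^2(\tilde P)_\omega\ominus L^2(P)$ which is doubly regular over $P$ is fast. Claim \ref{EP} and Lemma \ref{ascent}, applied to $P\subseteq\tilde P$, finish the proof. \hfill$\square$

The Gaussian deformation $\alpha_t\in{\rm Aut}(\tilde P)$ is the identity on $M\ot\mathcal G$ and satisfies $\alpha_t(1\otimes u_\gamma)=1\otimes e^{itW(c_\pi(\gamma))}u_\gamma$. Define representations of $\G$ on $L^2(\tilde P)$ by
$$\rho_k(\delta)\xi=\alpha_{1/k}(U_\delta)\,\xi\,U_\delta^*,$$
and let $\rho$ be their ultraproduct on $L^2(\tilde P)_\omega$.

\begin{claim}\label{twisted}
$\rho$ equals $\Ad U$ on $L^2(P)$ and is fast on the orthogonal complement. Each $\rho_k$ has no non-zero invariant vectors.
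\end{claim}

{\it Proof of Claim \ref{twisted}.} Since $\alpha_t\to{\rm id}$ pointwise in $\|\cdot\|_2$, we have $\rho=\Ad U$ on $L^2(\tilde P^\omega)$. On the complement of $L^2(\tilde P^\omega)$, the maps $(\xi_k)\mapsto(\alpha_{-1/k}(|\xi_k^*|))$ and $(\xi_k)\mapsto(|\xi_k|)$ show that $\rho$ is dominated by $\cE(\tilde P)$. So the first assertion follows from Claim \ref{EPt}.

For the vectors $e^{iW(v)}x$ and $e^{iW(w)}y$, with $x,y\in P$, the coefficient of $\rho_k$ is bounded as in \eqref{coef}, with $\ip{\gamma\cdot v}w$ replaced by $\exp(-\frac12\|k^{-1}c_\pi(\gamma)+\pi(\gamma)v-w\|^2)$. This function of $\gamma$ vanishes at infinity. Also, $p(\delta,\gamma)\to0$ as $\delta\to\infty$, for each $\gamma$. Thus $\rho_k$ is mixing. \hfill$\square$

We now reach a contradiction. Let $\vartheta$ be the automorphism of $\tilde P$ which fixes $P$ and sends $W(v)$ to $-W(v)$. Since $\vartheta\alpha_t\vartheta=\alpha_{-t}$, the formula $J_k\xi=\alpha_{1/k}(\vartheta(\xi^*))$ defines an antiunitary involution commuting with $\rho_k$. For $\xi\in L^2(P)$ we have $J_k\xi\to\xi^*$.

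Let $\Sigma$ be a finite symmetric generating set of $\G$, and put $D_k=\sum_{\delta\in\Sigma}(1-\rho_k(\delta))$. This positive operator is injective, and $\ip{D_k1}1\to0$. So there are positive numbers $\eps_k\to0$ and unit vectors $\eta_k=J_k\eta_k$ in the spectral subspace of $D_k$ for $[\eps_k^2,2\eps_k^2]$. The vector $(\eta_k)$ is $\rho$-invariant. By Claim \ref{twisted} it lies in $L^2(P)$, so it is a scalar, and it is real. Changing signs, we may assume that $\lim_\omega\|\eta_k-1\|_2=0$.

The formula $c(\delta)=\big(\eps_k^{-1}(\rho_k(\delta)\eta_k-\eta_k)\big)_k$ defines a cocycle for $\rho$, with
$$\sum_{\delta\in\Sigma}\|c(\delta)\|^2\geqslant2\qquad\text{and}\qquad\sum_{\delta\in\Sigma}c(\delta)=0.$$
A coboundary which satisfies the second equation is zero. By Claim \ref{twisted} and Lemma \ref{vanish}, $c$ therefore takes values in $L^2(P)$. Applying $J_k$ gives $c(\delta)=c(\delta)^*$. Since $|\rho_k(\delta)\eta_k|=U_\delta|\eta_k|U_\delta^*$, we get
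\begin{equation}\label{square}
\lim_\omega\ \eps_k^{-1}\big(U_\delta|\eta_k|^2U_\delta^*-|\eta_k|^2\big)=c(\delta)+c(\delta)^*=2c(\delta)\qquad\text{in }L^1(\tilde P).
\end{equation}

The absolute value is Lipschitz, so $\|U_\delta|\eta_k|U_\delta^*-|\eta_k|\|_2=O(\eps_k)$. By Claim \ref{EPt}, the scalars are the only $\Ad U$-invariant vectors of $L^2(\tilde P)_\omega$. Hence $\Ad U$ has spectral gap on $L^2(\tilde P)\ominus\C1$. It follows that $|\eta_k|=\tau(|\eta_k|)+\eps_k\xi_k$, for a sequence $\xi_k$ which is bounded in $L^2(\tilde P)$. Let $\xi$ be its weak limit along $\omega$. Substituting in \eqref{square}, and using $\lim_\omega\tau(|\eta_k|)=1$, we obtain $c(\delta)=U_\delta\xi U_\delta^*-\xi$. So $c$ is a coboundary, and hence zero. This is a contradiction. \hfill$\blacksquare$

\section{Construction of the Boundary Map}\label{4}

\noindent Put $\cM_0=M\ot\B(\ell^2\G)\supseteq P$, with its usual semifinite trace $\Tr$. It carries two commuting actions of $\G$. The first is $\Ad U_\delta$. The second, denoted $\theta_\gamma$, is conjugation by the right regular representation, and its fixed point algebra is $P$. Let $e_0\in\cM_0$ be the projection of $L^2(P)$ onto $L^2(M)\otimes1$. Then
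\begin{equation}\label{partition}
\sum_\gamma\theta_\gamma(e_0)=1=\sum_\delta U_\delta e_0U_\delta^*.
\end{equation}
The second equality holds because $E_{M\otimes1}\circ\triangle=\tau$ and $\triangle(M)(M\otimes1)$ is total in $L^2(P)$.

We induce the first action. Let $\cM$ be the von Neumann algebra of bounded measurable maps $x:G\to\cM_0$ with $x(\delta h)=U_\delta x(h)U_\delta^*$. Give it the trace $\Tr(x)=\int_\Omega\Tr(x(h))\,dh$, the action $(\sigma_gx)(h)=x(hg)$ of $G$, and the pointwise action $\theta$ of $\G$. By \eqref{partition}, the representation of $G$ on $L^2(\cM)$ is a multiple of the regular one.

The algebra $\cN=\cM^\theta$ consists of the $P$-valued maps. It has a finite $G$-invariant trace, and $\cN^G=\triangle(M)'\cap P=\C1$. Moore's theorem gives
\begin{equation}\label{ergodic}
\text{every element of $\cM$ fixed by $\theta(\G)$ and by $\sigma(K_0A)$ is a scalar.}
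\end{equation}
The projection $e\in\cM$ defined by $e(h)=U_{\lfloor h\rfloor}e_0U_{\lfloor h\rfloor}^*$ is $K$-invariant, has trace one, and satisfies
\begin{equation}\label{e}
\sum_\gamma\theta_\gamma(e)=1,\qquad\int_G\sigma_g(e)\,dg=1,\qquad\Tr\big(e\,\theta_\gamma\sigma_g(e)\big)=\mu_{|g|}(\gamma).
\end{equation}

Below, we identify an operator valued measure with the map it defines on bounded Borel functions.

\begin{theorem}\label{boundary}
There are projection valued measures $\Phi_b$ on $\cC$, indexed by $b\in\cC$, with values in $\cM$ and total mass $1$, such that:
\begin{enumerate}
\item $\sigma_g\Phi_b=\Phi_{gb}$, $\ \theta_\gamma\Phi_b(F)=\Phi_b(F\circ\gamma^{-1})$, and $\Phi_{tb}(F)=\Phi_b(F(t\,\cdot))$ for $t>0$.
\item There is $c_0\in(0,\infty)$ with $\int_\cC\Phi_b(F)\,db=c_0\big(\int_\cC F\big)1$, for all Borel functions $F\geqslant0$.
\item $\Tr(\Phi_b(E)\Phi_{b'}(E'))<\infty$, whenever $E,E'\subseteq\cC$ are compact and have disjoint sets of directions.
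\end{enumerate}
\end{theorem}

{\it Proof.} We first construct positive operator valued measures with these properties. For $F\in C_0(\overline\cC)$, put
$$\Psi^r(F)=\sum_\gamma F(e^{-r}\gamma o)\,\theta_\gamma\sigma_{a_r}(e).$$
Choose $R_j\to\infty$ such that $R_j^{-1}\int_0^{R_j}\Psi^r\,dr$ converges pointwise ultraweakly to a positive map $\Psi$. A compact subset of $\overline\cC\setminus\cC$ misses $e^{-r}X$ for large $r$, so $\Psi$ is a measure on $\cC$. By \eqref{e}, $\Tr(e\Psi^r(F))=\sum_\gamma F(e^{-r}\gamma o)\mu_r(\gamma)$. Thus Theorem \ref{length} gives $\Psi\neq0$.

It is immediate that $\Psi$ is $\theta$-equivariant and $K_0$-invariant, and that $\sigma_{a_s}\Psi(F)=\Psi(F(e^s\,\cdot))$. If $\sn\in N^+$, then $\sn_r=a_{-r}\sn a_r\to1$. The difference $\sigma_\sn\Psi^r(F)-\Psi^r(F)$ is supported on a translate of $\{h\in\G\backslash G\mid\lfloor h\sn_r\rfloor\neq\lfloor h\rfloor\}$, whose measure tends to zero. So $\Psi$ is $N^+$-invariant. By \eqref{ergodic}, $\Psi(\cC)$ is a positive scalar, and we divide by it. The measures $\Psi_{gb_+}=\sigma_g\Psi$ are then well defined and satisfy (1).

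\begin{claim}\label{c2}
The measures $\Psi_b$ satisfy (2).
\end{claim}

{\it Proof of Claim \ref{c2}.} Let $0\leqslant F\in C_c(\overline\cC)$. By \eqref{e}, $\int_G\sigma_g\Psi^r(F)\,dg$ is the scalar $\sum_\gamma F(e^{-r}\gamma o)$. The element $\sigma_{a_{-r}}\Psi^r(F)$ is $K$-invariant. So polar coordinates give, for $r\geqslant j+1$,
$$\int_{-j}^j\int_Ke^{ds}\,\sigma_{ka_s}\Psi^r(F)\,dk\,ds\leqslant Ce^{-dr}\sum_\gamma F(e^{-r}\gamma o).$$
Average over $r$, pass to the limit, and let $j\to\infty$. We get
$$\Xi(F):=\int_\cC\Psi_b(F)\,db\leqslant C\limsup_re^{-dr}\sum_\gamma F(e^{-r}\gamma o).$$
The unit balls around the points $\gamma o$ have bounded overlap, and their visual size from $o$ tends to zero. Comparing volumes, we obtain $\Xi([1,2]\times S')\leqslant C\int_{S'}dz$ for compact $S'\subseteq S$. Moreover, $\Xi(F(t\,\cdot))=t^{-d}\Xi(F)$ by (1). Hence $\Xi$ has a bounded density $f:S\to\cM^G$ with respect to the measure of $\cC$, and $f(\gamma z)=\theta_\gamma(f(z))$.

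The normal state $x\mapsto\Tr(xe)$ on $\cM^G$ is faithful by \eqref{e}. It is also $\theta$-invariant. Indeed, for $x\geqslant0$ in $\cM^G$ and $e'=\theta_\gamma(e)$, both $\Tr(xe)$ and $\Tr(xe')$ equal $\int_G\Tr(x^{1/2}e'x^{1/2}\sigma_g(e))\,dg$. In the associated Hilbert norm, $\|f(z)-f(z')\|$ is a $\G$-invariant function on $S\times S$. It is constant by ergodicity, and zero by separability. So $f$ is constant, and it is a scalar by \eqref{ergodic}. This scalar is non-zero since $\Psi\neq0$. \hfill$\square$

\begin{claim}\label{c3}
The measures $\Psi_b$ satisfy (3).
\end{claim}

{\it Proof of Claim \ref{c3}.} Let $0\leqslant F,F'\in C_c(\overline\cC)$ have supports with disjoint sets of directions. Then
$$\Tr\big(\sigma_g\Psi^r(F)\,\sigma_{g'}\Psi^{r'}(F')\big)=\sum_\delta q(\delta)\sum_\gamma F(e^{-r}\gamma o)F'(e^{-r'}\gamma\delta o),$$
where $q(\delta)=\Tr(\sigma_{ga_r}(e)\,\theta_\delta\sigma_{g'a_{r'}}(e))$ is a probability measure on $\G$. Suppose that $r,r'$ are large and that the term indexed by $\gamma$ is non-zero. Then $|\gamma|=r+O(1)$, and the angle at $o$ between $\gamma o$ and $\gamma\delta o$ is bounded below. So the geodesic from $\gamma o$ to $\gamma\delta o$ passes within bounded distance of $o$. This puts $\gamma^{-1}o$ within bounded distance of the point at distance $r$ from $o$ on the ray through $\delta o$. The inner sum is therefore bounded independently of $\delta,r,r'$. The function $\Tr(xy)$ is ultraweakly lower semicontinuous in each of $x,y\geqslant0$, so we may pass to the limit in $r$ and then in $r'$. \hfill$\square$

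It remains to replace $\Psi$ by a projection valued measure. For $E,E'$ as in (3), $\Psi(E)^{1/2}\Psi(E')^{1/2}$ is an $N^+$-invariant vector of $L^2(\cM)$, and so it vanishes. By regularity, $\Psi(E)\Psi(E')=0$ for all Borel sets with disjoint directions. It follows that the marginal $\Psi_S$ of $\Psi$ on $S$ is projection valued, and that $\Psi(fF)=\Psi_S(f)\Psi(F)=\Psi(F)\Psi_S(f)$ for bounded Borel functions $f$ on $S$.

Let $t$ be the radial coordinate on $\cC$, and put $y_s=\Psi(t^{is})$ for $s\in\R$. We have $t\circ\gamma^{-1}=j_\gamma t$ for a positive function $j_\gamma$ on $S$. So $y_s$ is $K_0N^+$-invariant, and
\begin{equation}\label{y}
\theta_\gamma(y_s)=\Psi_S(j_\gamma^{is})\,y_s,\qquad\sigma_{a_r}(y_s)=e^{irs}y_s.
\end{equation}
By \eqref{ergodic}, $y_{s_1}\cdots y_{s_m}$ is a scalar whenever $\sum s_i=0$. Also, $y_{-s}=y_s^*$, $y_0=1$, and $s\mapsto y_s$ is strongly continuous. Hence for small $s$ the $y_s$ are non-zero multiples of unitaries, and they define a continuous local homomorphism into the projective unitary group. This extends to $\R$ and lifts to a one-parameter unitary group $\ell^{is}\in\cM$ \cite{Ba54}. The unitaries $\ell^{is}$ commute with $\Psi_S$, are $K_0N^+$-invariant, and satisfy \eqref{y}. Let $\Phi$ be the joint spectral measure of $\ell$ and $\Psi_S$ on $\R_+\times S$, and put $\Phi_{gb_+}=\sigma_g\Phi$. Then (1) holds.

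For any $s$ and large $m$, the product $y_s(y_{-s/m})^m$ is a scalar, so $y_s\ell^{-is}$ is a scalar. As a function of $s$ it is continuous and positive definite. By Bochner's theorem, there is a probability measure $\nu$ on $\R_+$ with
$$\Psi_b(F)=\int\Phi_b(F(u\,\cdot))\,d\nu(u).$$
Thus $\int\Psi_b(F)\,db=\big(\int u^{-d}d\nu\big)\int\Phi_b(F)\,db$ for $F\geqslant0$, which gives (2). If $I$ is a compact interval with $\nu(I)>0$, then $\nu(I)\Phi_b(E)\leqslant\Psi_b(IE)$, which gives (3). \hfill$\blacksquare$

\section{Commutativity of the Boundary Map}\label{5}

\begin{theorem}\label{commute}
The measures $\Phi_b$, $b\in\cC$, from Theorem \ref{boundary} commute with each other.
\end{theorem}

The proof uses harmonic analysis on the light cone. Let $\kappa$ be the representation of $G$ on $L^2(\cC)$, and put $(S_uF)(x)=u^{d/2}F(ux)$ for $u>0$. The Mellin transform diagonalizes these unitaries and gives $\kappa=\int_\R^\oplus\pi_s\,ds$. Here $\pi_s$ is the spherical principal series, induced from a unitary character of $K_0AN^+$ which is trivial on $K_0N^+$. These representations are irreducible, and $\pi_s\cong\pi_{s'}$ only if $s=\pm s'$. By a {\it multiplier} we mean a bounded operator which acts as a scalar in each fiber.

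For $\psi\in C_c^\infty(\R_+)$, define
$$(R_\psi F)(x)=\int_\cC\psi([x,y])F(y)\,dy.$$
For ${\rm Im}\,s>0$, this sends $t^{-d/2+is}f(z)$ to $\widehat\psi(s)\,t^{-d/2-is}(\mathcal J_sf)(z)$. Here $\widehat\psi(s)=\int\psi(u)u^{d/2+is-1}du$, and $\mathcal J_s$ is the Knapp--Stein operator with kernel $|1-\ip z{z'}|^{-d/2-is}$. Up to a constant, its eigenvalues on the spherical harmonics of degree $\ell$ (real case) or bidegree $(j,k)$ (complex case) are
$$\frac{2^{-is}\,\Gamma(-is)}{\Gamma(\frac d2+is)}\cdot\frac{\Gamma(\ell+\frac d2+is)}{\Gamma(\ell+\frac d2-is)},\qquad\frac{\Gamma(-is)}{\Gamma(\frac{n+is}2)^2}\cdot\frac{\Gamma(j+\frac{n+is}2)\,\Gamma(k+\frac{n+is}2)}{\Gamma(j+\frac{n-is}2)\,\Gamma(k+\frac{n-is}2)},$$
where $\Gamma(\cdot)$ is Euler's function (see \cite{KS71,JW77}). For real $s$, the second factor in each formula has modulus one. The first is non-zero, has a simple pole at $0$, and is bounded away from that pole.

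If $\widehat\psi(0)=0$, we may therefore shift the Mellin contour to the real axis. We find that $R_\psi$ is bounded and equals $\cI$ times a multiplier. Here $\cI$ is the unitary defined by the second factors. It is independent of $\psi$, commutes with $\kappa(G)$, and satisfies $\cI S_u=S_{1/u}\cI$. We will use this for the functions
$$\varphi_\eps(u)=\varphi(u)-\eps^{d/2}\varphi(\eps u),\qquad0\leqslant\varphi\in C_c^\infty(\R_+),\quad\eps>0.$$

\begin{lem}\label{multiplier}
Let $T\in\cN\ot\B(L^2(\cC))$ be fixed by all $\sigma_g\otimes\Ad\kappa(g)$ and commute with all $1\otimes S_u$. Then $T=1\otimes m$ for a multiplier $m$.
\end{lem}

{\it Proof.} Write $T=\int^\oplus T_s\,ds$. For almost every $s$, $T_s$ commutes with the representation $L^2(\cN)\otimes\pi_s$. Decompose $L^2(\cN)=\C1\oplus\rho_0\oplus\rho_1$, where $\rho_0$ is a multiple of the sign character of $G/G^\circ$, and $\rho_1$ has no $G^\circ$-fixed vectors. Since $K_0\not\subseteq G^\circ$, the representation $\rho_0\otimes\pi_s$ has no $K$-fixed vector, so it does not contain $\pi_s$.

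The center of $N^+$ is a Euclidean space. Its Laplacian acts in $\rho_1$ as a positive operator which is injective, by Moore's theorem. This operator commutes with $K_0N^+$ and is scaled by $A$. Its imaginary powers show that $\rho_1|_{K_0AN^+}$ is equivalent to all its twists by unitary characters of $A$. Inducing to $G$, we see that the equivalence class of $\rho_1\otimes\pi_s$ does not depend on $s$. A separable representation contains only countably many inequivalent irreducible ones. So $\rho_1\otimes\pi_s$ does not contain $\pi_s$, for almost every $s$.

Consequently, $T_s$ preserves $\C1\otimes\pi_s$ and acts on it as a scalar. Since $1$ is separating for $\cN$, $T_s$ is a scalar. \hfill$\blacksquare$

\begin{lem}\label{flip}
Let $T\in\B(L^2(\cC\times\cC))$ commute with the operators $S_u$ and $R_{\varphi_\eps}$ acting in either variable, and with multiplication by bounded functions of $[x,y]$. Then $T$ commutes with the flip $(x,y)\mapsto(y,x)$.
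\end{lem}

{\it Proof.} Up to a null set, $(u,gK_0)\mapsto(u\,gb_+,gb_-)$ identifies $\R_+\times G/K_0$ with $\cC\times\cC$, and the measure becomes a multiple of $u^{d-1}du\,dg$. Functions of $u=[x,y]$ and dilations of $x$ generate $\B(L^2(\R_+))\otimes1$. So $T=1\otimes T_0$. We regard $T_0$ as an operator on $L^2(G)$ which vanishes on the complement of the right $K_0$-invariant functions. In this proof, $G$ acts by right translations.

The operators $S_u\otimes S_{1/u}$ are the translations by $A$, so $T_0$ commutes with $A$. The symmetric coordinates $(gb_+,u\,gb_-)$ therefore give the same operator $T_0$. If $w\in K$ exchanges $b_+$ and $b_-$, the flip acts in the fiber over $u$ as translation by $wa_{-\log u}$. So we must prove that $T_0$ commutes with $w$.

The centers of $N^+$ and $N^-$ generate a subgroup $G_1$ with Lie algebra $\mathfrak{so}(k+1,1)$, where $k=d$ in the real case and $k=1$ in the complex case. It has a standard basis $\sP_i,\sQ_i,\sH,\sM_{ij}$, with $1\leqslant i,j\leqslant k$ and $\sM_{ij}=-\sM_{ji}$. The $\sP_i$ and the $\sQ_i$ span the two centers, $\sH$ generates $A$, the $\sM_{ij}$ are tangent to $K_0$, and the $\sP_i+\sQ_i$ are tangent to $K$. The relations we need are
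$$[\sH,\sP_i]=\sP_i,\quad[\sH,\sQ_i]=-\sQ_i,\quad[\sQ_i,\sP_j]=2\delta_{ij}\sH-2\sM_{ij},\quad[\sM_{ij},\sP_l]=\delta_{jl}\sP_i-\delta_{il}\sP_j,$$
and the last one with $\sQ$ in place of $\sP$. Put $\sP^2=\sum\sP_i^2$, $\sQ^2=\sum\sQ_i^2$ and $\sB=\sum(\sP_i\sQ_i+\sQ_i\sP_i)$. These elements are $K_0$-invariant.

We say that $T_0$ {\it commutes formally} with a symmetric element $\mathsf E$ of the enveloping algebra if $\ip{T_0\mathsf E\xi}\eta=\ip{T_0\xi}{\mathsf E\eta}$ for all smooth vectors $\xi,\eta$. A sum of squares of Lie algebra elements is essentially self-adjoint on the smooth vectors \cite{Ne59,Jo75}. For such a sum, formal commutation implies commutation with the closure.

\begin{claim}\label{PQ}
$T_0$ commutes formally with $\sP^2$ and $\sQ^2$.
\end{claim}

{\it Proof of Claim \ref{PQ}.} By symmetry, it suffices to treat $\sQ^2$. For $\sn\in N^-$, put $|\sn|^2=[b_+,\sn b_+]$. With $y=gb_-$ fixed, almost every point of $\cC$ is uniquely of the form $u'g\sn b_+$. Its pairing with $u\,gb_+$ is $uu'|\sn|^2$. Compress $R_{\varphi_\eps}\otimes1$ by a non-negative function $f\in C_c(\R_+)$. Up to a constant, the result is convolution over $N^-$ with $f_1(|\sn|^2)-\eps^{d/2}f_1(\eps|\sn|^2)$, where
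$$f_1(v)=\iint\varphi(uu'v)f(u)f(u')(uu')^{d-1}du\,du'.$$
The second kernel has constant $L^1$-norm and tends to $0$ uniformly as $\eps\to0$. So the corresponding operator on $L^2(G)$ tends to $0$ weakly. Hence $T_0$ commutes with convolution by $f_1(|\sn|^2)$. Letting $\varphi$ and $f$ concentrate, we see that $T_0$ commutes with the mean over each sphere $\{|\sn|=r\}$, taken with respect to the polar decomposition of Haar measure. It thus commutes formally with the Taylor coefficients of these means at $r=0$.

In the real case, $|\sn|$ is a Euclidean norm, and the coefficient of $r^2$ is a positive multiple of $\sQ^2$.

In the complex case, put $m=n-1$. The Heisenberg algebra of $N^-$ has a basis $\sX_1,\dots,\sX_{2m},\sZ$ with $[\sX_i,\sX_{i+m}]=\sZ$, in which $|\exp(\sum v_i\sX_i+t\sZ)|^4=|v|^4+16t^2$. The coefficient of $r^2$ is a positive multiple of $\sD=\sum\sX_i^2$. So $T_0$ commutes with the closure of $\sD$, and formally with $\sD^2$. On the unit sphere, $(|v|^2,4t)=(\cos\alpha,\sin\alpha)$ has density proportional to $\cos^{m-1}\alpha$, and $v/|v|$ is uniform. Thus $|v|^4$ and $16t^2$ have means $\frac m{m+1}$ and $\frac1{m+1}$. The mean of $(\sum v_i\sX_i)^4$ over $|v|=1$ is $\frac{3(\sD^2-m\sZ^2)}{4m(m+1)}$. The coefficient of $r^4$ is therefore
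$$\frac{\sD^2-m\sZ^2}{32(m+1)^2}+\frac{\sZ^2}{32(m+1)}=\frac{\sD^2+\sZ^2}{32(m+1)^2}.$$
So $T_0$ commutes formally with $\sZ^2$, which is a multiple of $\sQ^2$. \hfill$\square$

It follows that $T_0$ commutes with the closure of the Laplacian $\sP^2+\sQ^2+\sH^2+\sum_{i<j}\sM_{ij}^2$ of $G_1$. By Nelson's theorem \cite{Ne59}, $T_0$ preserves the $G_1$-smooth vectors. Hence $T_0\mathsf E\xi=\mathsf ET_0\xi$ for every smooth $\xi$ and every $\mathsf E$ in the algebra generated by $\sP^2$, $\sQ^2$ and $\sH$.

The relations give $[\sQ_i,\sP^2]=\sP_i(4\sH+4-2k)-4\sum_j\sP_j\sM_{ij}$. If $\xi$ is $K_0$-invariant, then $\sM_{ij}\xi=0$ and $\sum_i\sM_{ij}\sQ_i\xi=(1-k)\sQ_j\xi$. Using also $\sum_i[\sQ_i,\sP_i]=2k\sH$, we get
\begin{align*}
[\sQ^2,\sP^2]\xi&=\sum_i\sQ_i\sP_i(4\sH+4-2k)\xi+\sum_i\sP_i\sQ_i(4\sH-4+2k)\xi\\
&=4\sH\big(\sB+k(2-k)\big)\xi.
\end{align*}
Apply this to a smooth $K_0$-invariant vector $\xi$ and to $T_0\xi$. We obtain $\sH(T_0\sB\xi-\sB T_0\xi)=0$. As $A$ has no invariant vectors in $L^2(G)$, $T_0$ commutes formally with $\sB$. Therefore it commutes with the closure of
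$$\sum_i(\sP_i+\sQ_i)^2=\sP^2+\sQ^2+\sB.$$

Put $K_1=K\cap G_1$. A right $K_0$-invariant function restricts on each coset $gK_1$ to a function on the sphere $K_1/(K_1\cap K_0)\cong S^k$. There the displayed operator is a multiple of the spherical Laplacian, and $w$, which can be chosen in $K_1$, acts as the antipodal map. The antipodal map acts by $(-1)^\ell$ on harmonics of degree $\ell$, so it is a function of the Laplacian. Thus $T_0$ commutes with $w$. \hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{commute}}
Represent $\cM$ faithfully and normally on a separable Hilbert space $\cH$. On $\cH\otimes L^2(\cC)=L^2(\cC,\cH)$, define
$$V(\xi\otimes F)(b)=c_0^{-1/2}\,\Phi_b(F)\xi.$$
Since each $\Phi_b$ is multiplicative, Theorem \ref{boundary}(2) shows that $V$ is an isometry in $\cM\ot\B(L^2(\cC))$. We write $R$ for $1\otimes R$ when $R\in\B(L^2(\cC))$. By Theorem \ref{boundary}(1), $V$ commutes with all $S_u$, and hence with multipliers. Also,
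$$(\theta_\gamma\otimes{\rm id})(V)=V\kappa(\gamma),\qquad(\sigma_g\otimes{\rm id})(V)=\kappa(g)^*V.$$
So Lemma \ref{multiplier} applies to $VV^*$ and to $\cI^*V\cI V^*$. The multiplier $1-VV^*$ commutes with the isometry $V$ and annihilates it, so $V$ is unitary. The second application then gives a unitary multiplier $m$ such that
\begin{equation}\label{intertwine}
R_{\varphi_\eps}V=VR_{\varphi_\eps}m,\qquad\text{for all }\varphi\text{ and }\eps.
\end{equation}

\begin{claim}\label{dilation}
$m=S_u$ for some $u>0$.
\end{claim}

{\it Proof of Claim \ref{dilation}.} For $0\leqslant F\in C_c(\cC)$ and almost every $b$, equation \eqref{intertwine} and Theorem \ref{boundary}(2) give
$$\Phi_b(R_{\varphi_\eps}mF)=\int\varphi_\eps([b,b'])\,\Phi_{b'}(F)\,db'\geqslant-c_0\,\eps^{d/2}\|\varphi\|_\infty\|F\|_1.$$
A set which is $\Phi_b$-null for almost every $b$ has measure zero. So the function $R_{\varphi_\eps}mF$ is real and satisfies the same lower bound almost everywhere.

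Take $F=f(t)f'(z)$ with $f,f'\geqslant0$. Let $0\leqslant F'\in C_c(\cC)$ have a support whose directions avoid the support of $f'$. The function $mF=(mf)f'$ is supported in the sector over the support of $f'$. On this sector, $R_\varphi F'$ has compact support, and $R_{\varphi_\eps}F'=R_\varphi F'-S_\eps R_\varphi F'$. Since $S_\eps\to0$ weakly, we get
$$\int(mF)(R_\varphi F')=\lim_{\eps\to0}\ip{R_{\varphi_\eps}mF}{F'}\geqslant0.$$
Let $f'$ and $F'$ concentrate at points. As $\varphi\geqslant0$ is arbitrary, we conclude that $mf\geqslant0$. In logarithmic coordinates, $m$ is thus a positivity preserving, translation invariant unitary on $L^2(\R)$. It is convolution with a finite positive measure whose Fourier transform has modulus one. Such a measure is a Dirac mass. \hfill$\square$

Replacing $\Phi_b$ by $\Phi_{tb}$ preserves the conclusions of Theorem \ref{boundary} and replaces $V$ by $S_tV$. Since $R_{\varphi_\eps}S_t=S_{1/t}R_{\varphi_\eps}$, the choice $t=u^{-1/2}$ makes $V$ commute with all $R_{\varphi_\eps}$. We make this choice.

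Let $E,E'\subseteq\cC$ be compact, and let the support of $\varphi$ miss the compact set $[E,E']$. For small $\eps$, the function $R_{\varphi_\eps}1_{E'}$ vanishes on $E$. Therefore
$$\int\varphi_\eps([b,b'])\,\Phi_b(E)\Phi_{b'}(E')\Phi_b(E)\,db'=0$$
for almost every $b$. Let $\eps\to0$ along a sequence. By Theorem \ref{boundary}(2), the same holds with $\varphi$ in place of $\varphi_\eps$. The integrand is now positive, so
\begin{equation}\label{isometry}
\Phi_b(E)\Phi_{b'}(E')=0,\qquad\text{for almost every $(b,b')$ with }[b,b']\notin[E,E'].
\end{equation}

Consider the unitary $\mathbf V=V_{12}V_{13}$ on $\cH\otimes L^2(\cC)\otimes L^2(\cC)$. It is given by
\begin{equation}\label{VV}
\mathbf V(\xi\otimes F\otimes F')(b,b')=c_0^{-1}\,\Phi_b(F)\Phi_{b'}(F')\xi.
\end{equation}
It commutes with $S_u$ and $R_{\varphi_\eps}$ in either variable. By \eqref{isometry}, for every open set $O\subseteq\R_+$ it preserves the space of functions supported on $\{[x,y]\in O\}$. Hence it commutes with functions of $[x,y]$. Lemma \ref{flip}, applied to the slices of $\mathbf V$, shows that $\mathbf V$ commutes with the flip. By \eqref{VV}, this says that $\Phi_b(F)\Phi_{b'}(F')=\Phi_{b'}(F')\Phi_b(F)$ for $F,F'\in C_c(\cC)$ and almost all $(b,b')$. Since $\sigma$ is continuous, $b\mapsto\Phi_b(F)$ is strongly continuous, and the identity holds for all $(b,b')$. \hfill$\blacksquare$

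\section{Proof of Theorem \ref{A}}\label{6}

\noindent Use $\Theta$ to identify $L(\G)$ with $L(\La)$, so that Assumption \ref{setup} holds. By Theorem \ref{commute}, the measures $\Phi_b$ generate an abelian von Neumann algebra $\cA\subseteq\cM$, invariant under $\sigma$ and $\theta$. Choose compact sets $E,E'\subseteq\cC$ of positive measure with disjoint directions. Since the operator in \eqref{VV} is isometric, $\Phi_b(E)\Phi_{b'}(E')\neq0$ for some $b,b'$. By Theorem \ref{boundary}(3), this is a non-zero projection of finite trace in $\cA$.

Convolution over $G$ shows that the norm continuous maps $G\to\cM_0$ in $\cA$ form a weakly dense $*$-subalgebra, invariant under $\sigma$ and $\theta$. Let $\cA_0\subseteq\cM_0$ be the abelian von Neumann algebra generated by their values at the identity. Since $x(h)=(\sigma_hx)(1)$, it contains all their values. So $\cA_0$ is invariant under $\theta$ and $\Ad U$, and every element of $\cA$ takes values in $\cA_0$ almost everywhere. In particular, $\cA_0$ contains a non-zero projection of finite trace.

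\begin{claim}\label{finite}
The algebra $B=\cA_0\cap P$ is finite dimensional.
\end{claim}

{\it Proof of Claim \ref{finite}.} The algebra $B$ is abelian and is normalized by all $U_\delta$. The basic construction of $M\otimes1\subseteq P$ is $\cM_0$. By \eqref{partition}, a $\triangle(M)$-central state on it would give an invariant mean on $\G$. So $\triangle(M)$ is not amenable relative to $M\otimes1$, and Theorem \ref{PV} gives $B\prec M\otimes1$. The normalizer of $B$ has trivial relative commutant, so $B\prec^sM\otimes1$ by \cite[Lemma 2.4(3)]{DHI19}.

The flip of $P$ fixes every $U_\delta$, so the same argument gives $B\prec^s1\otimes M$. By \cite[Lemma 2.8(2)]{DHI19}, the two relations imply that $B\prec^s\C1$, that is, $B$ is atomic. Since $\G$ acts ergodically on $B$ and preserves the trace, $B$ is finite dimensional. \hfill$\square$

For a non-zero projection $q\in\cA_0$, the projection $\bar q=\bigvee_\gamma\theta_\gamma(q)$ lies in $B$, and
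$$\tau(\bar q)=\Tr(\bar qe_0)\leqslant\sum_\gamma\Tr(\theta_\gamma(q)e_0)=\Tr(q).$$
So the traces of the non-zero projections of $\cA_0$ are bounded below. Hence $\cA_0$ has a minimal projection $q_1$ of finite trace. Minimal projections $q$ in distinct $\theta$-orbits give orthogonal projections $\bar q$. The minimal projections $U_\delta q_1U_\delta^*$ therefore lie in finitely many $\theta$-orbits. Choose representatives $q_1,\dots,q_m$ of these orbits. They all have the same finite trace.

Choose a finite set $F\subseteq\G$ such that $e_F=\sum_{\gamma\in F}\theta_\gamma(e_0)$ satisfies $\|q_i-q_ie_F\|_{2,\Tr}\leqslant\frac14\|q_1\|_{2,\Tr}$ for all $i$. Given $\delta\in\G$, write $U_\delta q_1U_\delta^*=\theta_\gamma(q_i)$. Then $\theta_\gamma(q_i)U_\delta q_1=U_\delta q_1$, and so
$$\|\theta_\gamma(e_F)U_\delta e_F\|_{2,\Tr}\geqslant\|\theta_\gamma(q_ie_F)\,U_\delta\,e_Fq_1\|_{2,\Tr}\geqslant\tfrac12\|q_1\|_{2,\Tr}.$$
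The square of the left side is a sum of $|F|^2$ numbers of the form $p(\delta,\gamma')$. By \eqref{p}, each of them is at most $\max_\lambda|\tau(u_\delta v_\lambda^*)|^2$. We conclude that
$$\inf_{\delta\in\G}\,\max_{\lambda\in\La}|\tau(u_\delta v_\lambda^*)|\geqslant\frac{\|q_1\|_{2,\Tr}}{2|F|}>0.$$
Theorem \ref{IPV} gives a unitary $w$ with $\mathbb T\G=w\mathbb T\La w^*$. Writing $u_\gamma=\chi(\gamma)wv_{\iota(\gamma)}w^*$ defines the required character and isomorphism. \hfill$\blacksquare$

\section{Proof of Corollary \ref{B}}

\noindent If the two factors are isomorphic, then $\pi_1Y\cong\pi_1Y'$ by Theorem \ref{A}. The Mostow--Prasad theorem \cite{Mo73,Pr73} shows that $Y$ and $Y'$ are isometric. The converse is clear.

Put $\G=\pi_1Y$. By Theorem \ref{A}, the natural map ${\rm Hom}(\G,\mathbb T)\rtimes\Out(\G)\to\Out(L(\G))$ is onto. To see that it is injective, suppose that a unitary $w$ satisfies $wu_\gamma w^*=\chi(\gamma)u_{\iota(\gamma)}$ for all $\gamma$. Every $x$ in the Fourier support of $w$ has a finite orbit under the maps $x\mapsto\iota(\gamma)x\gamma^{-1}$. If $x,y$ are in this support, then $y^{-1}x$ centralizes a finite index subgroup, so $x=y$ because $\G$ is icc. Thus $w\in\mathbb T\G$, the automorphism $\iota$ is inner, and $\chi=1$. Finally, ${\rm Hom}(\G,\mathbb T)=H^1(Y,\mathbb T)$, and $\Out(\G)=\Isom(Y)$ by the Mostow--Prasad theorem. \hfill$\blacksquare$

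\section{Proof of Corollary \ref{C}}

\noindent By Borel density, $\G$ is icc and has trivial amenable radical. So $C^*_r(\G)$ has a unique tracial state \cite{BKKO17}, and any isomorphism $C^*_r(\G)\cong C^*_r(\La)$ extends to the von Neumann algebras. We may therefore assume that $L(\G)\cong L(\La)$.

If $G$ has property (T), then $\La\cong\G$ by \cite{OA26a,OA26b}, where it is proved that every icc group commensurable with a property (T) lattice over local fields of characteristic zero is W$^*$-superrigid. Otherwise, $G$ is the identity component of the isometry group of a real or complex hyperbolic space. The two excluded groups correspond to $\mathbb H^2_\R$ (equivalently, $\mathbb H^1_\C$) and to $\mathbb H^3_\R$. In all other cases, Theorem \ref{A} applies. \hfill$\blacksquare$

\end{document}
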